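\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ini}{\operatorname{in}_{\prec}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\smallskip\par}

\title[Gr\"obner bases of normal lattice polytopes]{Gr\"obner bases of normal
lattice polytopes can require superpolynomial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
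The toric ideal of a normal lattice polytope of dimension $d$ is
Cohen--Macaulay and is generated in degree at most $d+1$. Sturmfels asked
whether these properties can always be passed on to an initial ideal: Is
there a Gr\"obner basis of degree at most $d+1$, and is there a
Cohen--Macaulay initial ideal? Both answers are known to be positive for
polytopes with a regular unimodular triangulation and, more generally, in the
$\Delta$-normal case.

In this article we show that in general both answers are negative. We
construct normal lattice polytopes of dimension $d$ for which every Gr\"obner
basis, with respect to every term order, has an element of degree
$2^{\Omega(\sqrt d)}$. The main tool is a completion theorem: the normal faces
of an arbitrary lattice polytope all occur as faces of a single normal
polytope whose dimension is larger by one. Its proof uses Breuer's
partition of the lattice points in a simplicial cone into discrete cones with
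atomic apexes.
\end{abstract}

\maketitle

\section{Introduction}

A lattice polytope $Q\subset\RR^n$ is \emph{normal} if, for all $j\geq1$,
every lattice point of $jQ$ is a sum of $j$ lattice points of $Q$. The
\emph{toric ideal} $I_Q$ records the affine relations among the lattice points
of $Q$. If $Q$ is normal of dimension $d$, then $I_Q$ is Cohen--Macaulay by a
theorem of Hochster, and it is generated in degree at most $d+1$, no matter
how many lattice points $Q$ has. \cite{Hochster}, \cite[Theorem~13.14]{Book}

For computations, and for applications to integer programming, one needs a
Gr\"obner basis of $I_Q$ rather than a generating set. A careless choice of
term order can produce large degrees even for a line segment. Sturmfels asked
whether a careful choice always avoids this. \cite{Book,Equations,OT}
\begin{enumerate}
\item[(Q1)] If $Q$ is normal of dimension $d$, does $I_Q$ have a Gr\"obner
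basis of degree at most $d+1$?
\item[(Q2)] If $Q$ is normal, does $I_Q$ have a Cohen--Macaulay monomial
initial ideal?
\end{enumerate}

If $Q$ has a regular unimodular triangulation, then the Stanley--Reisner ideal
of that triangulation is an initial ideal of $I_Q$ and both answers are
positive. \cite[Chapter~8]{Book} Ohsugi and Hibi found a normal polytope
without such a triangulation. \cite{OH} The closest earlier work is that of
O'Shea and Thomas, who built on a construction of Ho\c{s}ten and Thomas to
answer both questions positively for $\Delta$-normal configurations.
\cite{HT,OT} For polytopes, this means that there is a regular triangulation
into normal lattice simplices. To our knowledge, both questions have remained
open in general.

Our main result is that the bound in (Q1) cannot be replaced by any polynomial
in $d$. It holds over every field.

\begin{theorem}
\label{thm:main}
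Let $k\geq1$ and $d\geq 6144(k+2)^2$ be integers. There is a normal lattice
polytope $Q$ of dimension $d$ such that, for every term order $\prec$, some
minimal generator of $\ini(I_Q)$ is divisible by the $2^k$-th power of a
variable. In particular, every Gr\"obner basis of $I_Q$ has an element of
degree at least $2^k$.
\end{theorem}

Taking $k$ as large as possible gives the lower bound $2^{\Omega(\sqrt d)}$,
and this settles both questions.

\begin{theorem}
\label{thm:questions}
For every $d\geq 3.6\cdot10^6$ there is a normal lattice polytope $Q$ of
dimension $d$ such that $I_Q$ has no Gr\"obner basis of degree at most $d+1$
and no Cohen--Macaulay monomial initial ideal.
\end{theorem}

We have not tried to optimize the constants. The difficulty is that $Q$ has to
be normal, which is a strong restriction, and at the same time has to be rich
enough to defeat all term orders. The following completion theorem separates
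these two requirements.

\begin{theorem}
\label{thm:completion}
Let $P\subset\RR^n$ be any lattice polytope. There is a normal lattice
polytope $Q\subset\RR^{n+1}$ of dimension $\dim(P)+1$ that contains
$P\times\{1\}$ and has $F\times\{1\}$ as a face for every normal face $F$ of
$P$.
\end{theorem}

The proof of Theorem~\ref{thm:completion} uses a result from Breuer's work on
Ehrhart $f^*$-vectors. \cite{Breuer} He partitions the lattice points in an
open simplicial cone into discrete cones whose apexes, the \emph{atomic}
points, have bounded level. Thus every lattice point consists of one atomic
summand of bounded size and a supply of generators. Breuer counts these
decompositions. We use them to prove normality, by dealing out the summands
among $j$ parts. The method is akin to the proofs that large dilates, and
polytopes with long edges, are normal. \cite{BGT,Gubeladze} Here, however, the
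prescribed faces have to remain as small as they are.

It then suffices to find a polytope, not necessarily normal, in which every
term order fails on some normal face.

\begin{theorem}
\label{thm:faces}
For every $k\geq1$ there is a lattice polytope $P$ with
$\dim(P)<6144(k+2)^2$ that has the following property. For every term order
$\prec$ there is a normal face $F$ of $P$ such that some minimal generator of
$\ini(I_F)$ is divisible by the $2^k$-th power of a variable.
\end{theorem}

The strategy of assembling local obstructions that no term order can avoid
simultaneously goes back to the example of Ohsugi and Hibi. In our case the
face $F$ is selected by repeated use of the pigeonhole principle.

Finally, Theorem~\ref{thm:main} shows that Breuer's partition has no analogue
for standard monomials. Applied to a triangulation of $Q$, his result
partitions the lattice points in the cone over $Q$ into discrete cones with
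apexes at height at most $d+1$. For normal $Q$, these lattice points are in
bijection with the standard monomials of any term order. Nevertheless we have
the following.

\begin{corollary}
\label{cor:cones}
Let $Q$ be as in Theorem~\ref{thm:main} and fix any term order. If the set of
exponent vectors of standard monomials is written as a union of discrete cones
generated by unit vectors, then one of these cones has an apex of degree at
least $2^k-1$.
\end{corollary}

\bigskip

The sections are arranged as follows. Section~\ref{sec:prelim} collects the
facts we need about toric ideals and atomic lattice points and gives a small
example of the mechanism that forces large degrees. In
Section~\ref{sec:completion} we prove the completion theorem. In
Section~\ref{sec:chains} we show that the mechanism can be set up for an
arbitrary objective function. In Section~\ref{sec:groebner} we translate this
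into polytopes and deduce the remaining results.

\section{Preliminaries}
\label{sec:prelim}

\emph{Note: Our references for standard facts are \cite{Book} for Gr\"obner
bases and \cite{Ziegler} for polytopes.}

\subsection{Geometry}

We write $\cone_\RR(g_1,\ldots,g_e)$ for the set of non-negative real
combinations of the vectors $g_i$, and $\cone_\ZZ(g_1,\ldots,g_e)$ for the set
of non-negative integral combinations. A translate
$z+\cone_\ZZ(g_1,\ldots,g_e)$ with linearly independent $g_i$ is a
\emph{discrete cone} with \emph{apex} $z$. Inequalities between vectors are
meant componentwise. The positive and negative parts of a vector $v$ are $v^+$
and $v^-$, so that $v=v^+-v^-$. Faces are non-empty, and normality always
refers to the ambient lattice.

\subsection{Toric ideals}

Fix a field $\Bbbk$. For a lattice polytope $P\subset\RR^n$, let $S_P$ be the
polynomial ring over $\Bbbk$ with one variable $X_a$ for each
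$a\in P\cap\ZZ^n$. The toric ideal $I_P$ is the kernel of the map
$S_P\to\Bbbk[t_1^{\pm1},\ldots,t_n^{\pm1},u]$ with $X_a\mapsto t^au$. The
\emph{fiber} of a monomial is the set of all monomials with the same image.

Let $\prec$ be a term order on $S_P$. Monomials outside $\ini(I_P)$ are called
\emph{standard}. Each fiber contains exactly one standard monomial, namely its
smallest element. Every minimal generator of $\ini(I_P)$ is the leading
monomial of some element of every Gr\"obner basis with respect to $\prec$.

\begin{lemma}
\label{lem:face}
Let $F$ be a face of $P$ and restrict $\prec$ to $S_F$. Then every minimal
generator of $\ini(I_F)$ is a minimal generator of $\ini(I_P)$.
\end{lemma}

\begin{proof}
Applying a supporting functional of $F$ shows that the fiber of a monomial in
$S_F$ lies entirely in $S_F$. So such a monomial is standard for $I_F$ if and
only if it is standard for $I_P$, and the same holds for its divisors.
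\end{proof}

The weight vectors $w$ with $\operatorname{in}_w(I_P)=\ini(I_P)$ form a
non-empty open cone. \cite[Chapters~1 and~2]{Book} We may therefore choose
such a $w$ whose entries $w(a)$ are linearly independent over $\QQ$, and we
call it a \emph{generic weight} for $\prec$. Distinct monomials then have
distinct weights, and the standard monomial of a fiber is its lightest
element.

\begin{lemma}
\label{lem:secondbest}
Let $f$ and $g$ be coprime monomials in the same fiber, and suppose that $g$
is the only element of this fiber that is lighter than $f$. Then $f$ is a
minimal generator of the initial ideal.
\end{lemma}

\begin{proof}
The monomial $f$ is not standard. Suppose that $f=X_af'$ and that $f'$ is not
standard. Then the fiber of $f'$ contains a lighter monomial $g'$. So $X_ag'$
lies in the fiber of $f$ and is lighter than $f$, whence $X_ag'=g$. This
contradicts coprimality.
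\end{proof}

\subsection{Atomic lattice points}

Let $g_1,\ldots,g_e\in\ZZ^n$ be linearly independent, and let
$z=\sum_i\lambda_ig_i$ be a lattice point with all $\lambda_i>0$. Its
\emph{level} is $\lev(z)=\lceil\sum_i\lambda_i\rceil$. The point $z$ is
\emph{atomic} if $\lambda_i\leq1$ for all indices $i<\lev(z)$.

\begin{theorem}[Breuer {\cite[Theorem~4 and Section~3]{Breuer}}]
\label{thm:breuer}
Every atomic point has level at most $e$, and
\[
\relint(\cone_\RR(g_1,\ldots,g_e))\cap\ZZ^n
=\bigsqcup_{z\text{ atomic}}\big(z+\cone_\ZZ(g_1,\ldots,g_{\lev(z)})\big).
\]
\end{theorem}

We will use two features of this partition: the atomic summand of a lattice
point has bounded level, and it lies in the same open cone as the point
itself.

\subsection{Long improving moves}
\label{sec:example}

Gr\"obner bases of toric ideals are test sets for integer programs.
\cite{Thomas} From this point of view, the following example explains what we
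are looking for. Consider the integer points $y=(y_0,\ldots,y_k)$ with
\[
0\leq y_t\leq 2^t\quad(0\le t\le k)\qquad\text{and}\qquad
2y_{t-1}\leq y_t\quad(1\le t\le k),
\]
and maximize $y_0-\varepsilon(y_1+\cdots+y_k)$ for a small $\varepsilon>0$.
The only feasible point that is better than the origin is $(1,2,\ldots,2^k)$,
so every test set contains this long vector. On the other hand, rounding down
turns real solutions into integer solutions, for every integral right-hand
side, and this property corresponds to normality. Such rounding arguments are
classical for systems with at most one negative coefficient per inequality,
see \cite{CV} for the underlying least element property.

The example depends on the objective function. We need one variable with a
large gain and many variables with very small losses, whatever the term order
is. Producing these is the purpose of Section~\ref{sec:chains}.

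\section{Completing normal faces to a normal polytope}
\label{sec:completion}

To prove Theorem~\ref{thm:completion}, we cut $Q$ out of the cone over $P$.
Along the normal faces of $P$ the polytope $Q$ ends at height $1$, and away
from them it rises steeply to a large height $H$. We need one elementary fact
about distributing equal summands.

\begin{lemma}
\label{lem:dealing}
Let $E$ and $j$ be positive integers, let $\theta$ be a multiple of $E$ and
let $0\leq\alpha\leq\theta$. Start with $j$ counters that have the values
$\alpha,0,\ldots,0$, and repeatedly add $E$ to a counter of smallest value.
Then at every stage either all counters are at most $\theta$ or all counters
are at least $\theta$.
\end{lemma}

\begin{proof}
Consider the first addition after which some counter exceeds $\theta$. Just
before it, all counters are greater than $\theta-E$. All counters other than
the first are multiples of $E$, so they are at least $\theta$. If $E$ is added
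to the first counter, then all counters are now at least $\theta$. Otherwise
$E$ is added to a smallest counter whose value is at least $\theta$, and the
same conclusion holds. Counters never decrease, so it holds from then on.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completion}]
We identify $P$ with $P\times\{1\}$ and write $\hgt(x)=x_{n+1}$. Let $C$ be
the cone over $P$ and let $D=\dim(P)+1$ be its dimension. Let $\mathcal F$ be
the set of normal faces of $P$. It contains the vertices, so it is non-empty.
For each $F\in\mathcal F$ choose an integral linear functional $\ell_F$ that
is non-negative on $C$ and whose zero set in $C$ is the cone over $F$. Define
\[
\psi(x)=\min_{F\in\mathcal F}\ell_F(x)\qquad\text{and}\qquad
C_F=\{x\in C \mid \psi(x)=\ell_F(x)\}.
\]
The sets $C_F$ are pointed rational polyhedral cones that cover $C$, and
$\psi$ is linear on each of them.

\step{Generators and constants.}

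Consider an extreme ray of some $C_F$. If $\psi$ vanishes on this ray, then it
is an extreme ray of the cone over $F$, which is contained in $C_F$. So it is
spanned by a vertex of $F$. We call this vertex a \emph{light generator}. It
has $\hgt=1$ and $\psi=0$.

There are finitely many other extreme rays. Hence there is a positive integer
$E$ such that each of them contains a lattice point $g$ with $\psi(g)=E$. We
call these points \emph{heavy generators}.

Let $B$ be the largest height of a generator, and let $\Lambda$ be the largest
value of any $\ell_F$ on $P$. Choose a multiple $T$ of $E$ with
\[
T\geq DE\qquad\text{and}\qquad T\geq\Lambda D(D+2),
\]
and put $K=2DB$ and $H=1+KT$. We define
\[
Q=\{x\in C \mid \hgt(x)\leq 1+K\psi(x)\ \text{ and }\ \hgt(x)\leq H\}.
\]
The first condition is the conjunction of the linear inequalities
$\hgt\leq1+K\ell_F$, so $Q$ is a rational polytope. It contains
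$\conv(\{0\}\cup P)$ and has dimension $D$. For $F\in\mathcal F$, the face of
$Q$ on which $\ell_F$ vanishes is $\conv(\{0\}\cup F)$. Therefore $F$ is a
face of $Q$.

It remains to show that every lattice point $x\in jQ$ is a sum of $j$ lattice
points of $Q$. This also shows that $Q$ is a lattice polytope: if $v$ is a
vertex and $jv$ is integral, then all $j$ summands of $jv$ must be equal to
$v$. So let $x\in C$ be a lattice point with
\begin{equation}
\label{eqn:dilate}
\hgt(x)\leq j+K\psi(x)\qquad\text{and}\qquad\hgt(x)\leq jH.
\end{equation}
We distinguish three cases.

\step{Case 1: $\psi(x)=0$.}

Here $x$ lies in the cone over some $F\in\mathcal F$, and $\hgt(x)\leq j$. As
$F$ is normal, $x$ is a sum of $\hgt(x)$ lattice points of $F$. We take the
remaining summands to be $0\in Q$.

\step{Case 2: $0<\psi(x)\leq 2jT$.}

Choose $F$ with $x\in C_F$. By Carath\'eodory's theorem, $x$ lies in the
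relative interior of a cone spanned by at most $D$ linearly independent
generators of $C_F$. Theorem~\ref{thm:breuer} writes $x$ as the sum of an
atomic point $z$ of this cone, some heavy generators and some light
generators. All these summands lie in $C_F$, so $\psi$ is additive on them.

Since $\psi(x)>0$, the cone has a heavy generator. The point $z$ lies in the
relative interior and has level at most $D$, so
\[
1\leq\psi(z)\leq DE\leq T\qquad\text{and}\qquad\hgt(z)\leq DB.
\]
In particular, $z$ and all heavy generators satisfy $\hgt\leq DB\,\psi$.

We first distribute $z$ and the heavy summands among $j$ parts. We put $z$
into the first part, and then add the heavy summands one at a time to a part
on which $\psi$ is currently smallest. Call the resulting vectors
$y_1,\ldots,y_j$. We have $\sum_i\psi(y_i)=\psi(x)\leq2jT$, so
Lemma~\ref{lem:dealing} with $\theta=2T$ gives $\psi(y_i)\leq2T$ for all $i$.
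Define the \emph{capacity} of the $i$-th part to be the integer
\[
H_i=1+K\min(\psi(y_i),T).
\]
No part exceeds its capacity, because
\[
\hgt(y_i)\leq DB\,\psi(y_i)\leq 2DB\min(\psi(y_i),T)<H_i.
\]
By Lemma~\ref{lem:dealing} with $\theta=T$, either all $\psi(y_i)$ are at most
$T$ or all are at least $T$. Accordingly, $\sum_iH_i$ equals $j+K\psi(x)$ or
$jH$. In both cases $\sum_iH_i\geq\hgt(x)$ by (\ref{eqn:dilate}).

The light summands have height $1$. So we can add them to the parts in such a
way that the resulting vectors $x_1,\ldots,x_j$ satisfy $\hgt(x_i)\leq H_i$.
As $\psi(x_i)=\psi(y_i)$, every $x_i$ lies in $Q$.

\step{Case 3: $\psi(x)>2jT$.}

Now we use the vertices of $P$ as generators. The point $x$ lies in the
relative interior of a cone spanned by linearly independent vertices
$g_1,\ldots,g_e$ of $P$, with $e\leq D$. Theorem~\ref{thm:breuer} gives
\[
x=z+\sum_{i=1}^e n_ig_i\qquad\text{with }0\leq n_i\in\ZZ
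\text{ and }\hgt(z)=\lev(z)\leq D.
\]
Let $y=\sum_i\max(\lfloor n_i/j\rfloor-D,\,0)\,g_i$. The point $x/j-y$ lies in
$C$ and has height at most $D+D(D+1)=D(D+2)$. Hence, for every
$F\in\mathcal F$,
\[
\ell_F(y)\geq\ell_F(x)/j-\Lambda D(D+2)>2T-T=T.
\]
Moreover $\hgt(y+z)\leq H$. Indeed, if $y=0$ this follows from $D\leq H$, and
if $y\neq0$ then $\hgt(y)\leq\sum_in_i/j-D\leq H-D$.

Start with the $j$ parts $y+z,y,\ldots,y$. What remains of $x$ is a sum of
vertices $g_i$, each of height $1$. Since $\hgt(x)\leq jH$, we can distribute
them so that every part has height at most $H$. Each resulting part $x_i$ lies
in $y+C$. So $\psi(x_i)\geq T$ and $\hgt(x_i)\leq H\leq1+K\psi(x_i)$, which
means that $x_i\in Q$.
\end{proof}

\section{Doubling chains for arbitrary gains}
\label{sec:chains}

We now show that a system like the one in Section~\ref{sec:example} can be
found for every objective function, provided that we may choose the columns of
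the constraint matrix from a large supply. Fix $k\geq1$ and put
\[
s=8(k+3),\qquad p=64s+1,\qquad r=(6k+2)p,\qquad m=4k+1.
\]
Let $\cV$ be the set of vectors in $\{0,1,-1\}^r$ that have exactly $p$
entries equal to $1$ and exactly $p$ entries equal to $-1$. Note that
$\cV=-\cV$. An $r\times m$ matrix $V$ with columns $v_1,\ldots,v_m\in\cV$ is
\emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(A1)] Every row of $V$ has at most one negative entry.
\item[(A2)] If $y\in\RR^m$ and $Vy\in\ZZ^r$, then $y\in\ZZ^m$.
\end{enumerate}
Property (A2) implies that the columns of $V$ are linearly independent.

\begin{proposition}
\label{prop:chain}
Let $c:\cV\to\RR$ be an injective function with $c(-v)=-c(v)$ for all $v$.
Then there exist an admissible matrix $V$, with columns $v_1,\ldots,v_m$, and
a vector $M\in\ZZ^m_{>0}$ with largest entry $2^k$, such that the function
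$G(y)=\sum_jc(v_j)y_j$ has the following properties.
\begin{enumerate}
\item $G(M)>0$.
\item $G(y)<0$ for all $y\in\ZZ^m\setminus\{0,M\}$ with $0\leq y\leq M$ and
$Vy\leq(VM)^+$.
\end{enumerate}
\end{proposition}

We call $c(v)$ the \emph{gain} of $v$. The first column will have the largest
possible gain. The other columns come in pairs whose gains almost cancel, and
each pair plays the role of one variable $y_t$ in Section~\ref{sec:example}.

\begin{proof}
After scaling we may assume that the maximum of $c$ is $1$, so that
$|c|\leq1$. Choose $v_1$ with $c(v_1)=1$ and set $M_1=1$. Let
$\delta=2^{-k-2}$.

We append the remaining columns, together with their \emph{multiplicities}
$M_j$, in $2k$ steps. At any stage, we call a row \emph{fresh} if all its
entries so far are zero, and \emph{open} if none of them is negative. The
\emph{load} of row $i$ is the sum $\sum_jV_{ij}M_j$ over the columns chosen so
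far. New columns will only have non-zero entries in open rows. So once a row
has received a negative entry, all its entries in later steps are zero.

\step{A single step.}

The input of a step is a number $N\in\{s,8s\}$ and a set of $2N$ open rows
that all have the same load $L>0$. Label these rows $\rho(i,b)$, where
$1\leq i\leq N$ and $b\in\{0,1\}$. Put $q=64s/N$ and reserve the following
fresh rows:
\begin{itemize}
\item rows $\sigma(i,b,l)$ for $1\leq i\leq N$, $b\in\{0,1\}$ and
$1\leq l\leq q$,
\item one row $\pi$,
\item a set $\Omega$ of $p-N>0$ rows.
\end{itemize}
These are $128s+1+p-N\leq3p$ rows. For $x\in\{0,1\}^N$ let $v(x)$ be the
vector with entry $1$ in row $\pi$ and in all rows $\sigma(i,x_i,l)$, with
entry $-1$ in all rows $\rho(i,x_i)$ and in all rows of $\Omega$, and with
entry $0$ elsewhere. It has $qN+1=p$ positive and $p$ negative entries, so
$v(x)\in\cV$.

Divide $[-1,1]$ into $2^{k+3}$ intervals of length $\delta$. One of them
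contains $c(v(x))$ for at least $2^{N-k-3}$ words $x$. By Hoeffding's
inequality \cite{Hoeffding}, the number of words within Hamming distance $N/4$
of a given word is at most
\[
2^Ne^{-N/8}\leq2^Ne^{-(k+3)}<2^{N-k-3}.
\]
So there are words $x$ and $x'$ that differ in more than $N/4$ positions and
whose gains lie in the same interval. Name them so that $c(v(x))<c(v(x'))$. We
append the two columns $v=v(x)$ and $v'=-v(x')$, both with multiplicity $L$.
Their gains satisfy
\begin{equation}
\label{eqn:smallloss}
-\delta\leq c(v)+c(v')<0.
\end{equation}
The following table lists all rows in which $v$ or $v'$ is non-zero.
\[
\begin{array}{ll|rr}
\text{row}& & v& v'\\ \hline
\pi & & 1&-1\\
\text{any row of }\Omega & &-1& 1\\
\rho(i,x_i) & \text{with }x_i=x_i' &-1& 1\\
\sigma(i,x_i,l) & \text{with }x_i=x_i' & 1&-1\\
\rho(i,x_i) & \text{with }x_i\neq x_i' &-1& 0\\
\rho(i,x_i') & \text{with }x_i\neq x_i' & 0& 1\\
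\sigma(i,x_i,l) & \text{with }x_i\neq x_i' & 1& 0\\
\sigma(i,x_i',l) & \text{with }x_i\neq x_i' & 0&-1
\end{array}
\]
All these rows were open, and none receives two negative entries. So (A1) is
preserved. The sixth and seventh lines of the table show that the step
produces
\begin{enumerate}
\item[(a)] more than $N/4$ open rows of load $2L$, and
\item[(b)] more than $qN/4=16s$ open rows of load $L$.
\end{enumerate}

\step{The whole chain.}

The column $v_1$ provides $p\geq16s$ open rows of load $1$. Suppose that
$1\leq t\leq k$ and that we have $16s$ open rows of load $2^{t-1}$. We perform
a step with $N=8s$ on them. By (a), this gives $2s$ open rows of load $2^t$.
On these we perform a step with $N=s$. By (b), this gives $16s$ open rows of
load $2^t$, and we continue with $t+1$.

In total we obtain $4k+1=m$ columns. They use at most $2p+2k\cdot3p=r$ rows,
so we never run out of fresh rows. The two steps in round $t$ have
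multiplicities $2^{t-1}$ and $2^t$. Hence the largest entry of $M$ is $2^k$,
and (\ref{eqn:smallloss}) gives
\[
G(M)\geq1-\delta\sum_{t=1}^k(2^{t-1}+2^t)>1-3\cdot2^k\delta>0.
\]
This proves (1).

\step{The matrix $V$ satisfies (A2).}

Let $Vy$ be integral. We go through the steps in reverse order, and write
$y_v$ and $y_{v'}$ for the two coordinates of $y$ that belong to the current
step. Assume that all later coordinates are integers, and pick $i$ with
$x_i\neq x_i'$. The rows $\sigma(i,x_i,1)$ and $\sigma(i,x_i',1)$ are zero in
all earlier columns, and their entries in the current step are $(1,0)$ and
$(0,-1)$. So $y_v$ and $y_{v'}$ are integers. In the end $y_1v_1$ is integral,
and hence so is $y_1$.

\step{All other points have negative gain.}

Let $y\in\ZZ^m$ satisfy $0\leq y\leq M$ and $Vy\leq(VM)^+$. In every step, the
row $\pi$ and the rows of $\Omega$ are non-zero only in the two columns of
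that step, and $VM$ vanishes in these rows. They yield $y_v\leq y_{v'}$ and
$y_{v'}\leq y_v$. Therefore $y_v=y_{v'}$ and
\[
G(y)=y_1+\sum_{\text{steps}}y_v\,(c(v)+c(v')).
\]
If $y_1=0$ and $y\neq0$, then $G(y)<0$ by (\ref{eqn:smallloss}).

If $y_1=1$, we show by induction on the steps that $y=M$. Suppose that $y$
agrees with $M$ in all columns before a given step. Consider a row
$\rho(i,x_i)$ of this step with $x_i\neq x_i'$. The earlier columns contribute
$L$ to this row of $Vy$ and of $VM$. Its entry in column $v$ is $-1$, and all
its later entries are zero. So $VM$ vanishes in this row, and the constraint
reads $L-y_v\leq0$. As $y_v\leq L$, we get $y_v=y_{v'}=L$. This proves (2).
\end{proof}

\section{What Gr\"obner bases must contain}
\label{sec:groebner}

We now build one polytope that has a normal face for every admissible matrix.
The set $\cV$ is very large. To keep the dimension small, we use the Cayley
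construction over the moment curve, where any $m$ points span a face.
\cite[Lecture~0]{Ziegler}

For each pair $\{v,-v\}\subset\cV$ fix one of its two elements and denote it
by $\bar v$. Also fix integers $\tau_v=\tau_{-v}$ that are distinct for
distinct pairs. In $\ZZ^r\times\ZZ^r\times\ZZ^{2m+1}$ consider the points
\[
b_i=(e_i,\,0,\,0)\quad(1\leq i\leq r),\qquad
a_v=\big(v^+,\,\bar v,\,(1,\tau_v,\ldots,\tau_v^{2m})\big)\quad(v\in\cV),
\]
and let $P$ be their convex hull. These points satisfy
\begin{equation}
\label{eqn:relation}
a_v-a_{-v}=\sum_{i=1}^r v(i)\,b_i,
\end{equation}
where $v(i)$ is the $i$-th entry of $v$. The linear functional
\[
\deg(x,x',x'')=x_1+\cdots+x_r+(1-p)\,x''_0
\]
takes the value $1$ on all of them. Consequently
\begin{equation}
\label{eqn:dimension}
\dim(P)\leq2r+2m=6144k^2+20500k+6150<6144(k+2)^2.
\end{equation}
For an admissible matrix $V$ with columns $v_1,\ldots,v_m$, let $F_V$ be the
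convex hull of all $b_i$ and all $a_{\pm v_j}$.

\begin{lemma}
\label{lem:normalface}
Let $V$ be admissible.
\begin{enumerate}
\item $F_V$ is a normal face of $P$. Its lattice points are the $b_i$ and the
$a_{\pm v_j}$.
\item For $\beta\in\ZZ^r$ and $\mu\in\ZZ^m$, the monomials
\[
X^{(y)}=\prod_{i=1}^rX_{b_i}^{(\beta-Vy)_i}\,
\prod_{j=1}^mX_{a_{v_j}}^{y_j}X_{a_{-v_j}}^{\mu_j-y_j},
\]
where $y\in\ZZ^m$ ranges over the solutions of $0\leq y\leq\mu$ and
$Vy\leq\beta$, form a complete fiber if there is at least one solution.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients of the polynomial $\prod_j(\tau-\tau_{v_j})^2$, which has
degree $2m$, define a linear functional on the third block of coordinates. It
vanishes on all $b_i$ and all $a_{\pm v_j}$, and it is positive on the other
points $a_v$. So $F_V$ is a face.

Let $z$ be a lattice point in the cone over $F_V$ and write
\[
z=\sum_i\alpha_ib_i+\sum_j\big(y_ja_{v_j}+y_j'a_{-v_j}\big)
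\]
with non-negative real coefficients. Put $\mu=y+y'$ and $\beta=\alpha+Vy$. By
(\ref{eqn:relation}),
\[
z=\sum_i\beta_ib_i+\sum_j\mu_ja_{-v_j}.
\]
The second block of $z$ is $\sum_j\mu_j\bar v_j$, and $\bar v_j=\pm v_j$. So
(A2) shows that $\mu$ is integral and is determined by $z$. The first block
then shows the same for $\beta$. Thus the representations of $z$ correspond
bijectively to the real solutions $y$ of
\begin{equation}
\label{eqn:system}
0\leq y\leq\mu,\qquad Vy\leq\beta,
\end{equation}
and a representation has integer coefficients if and only if $y$ is integral.

Let $y$ be a real solution of (\ref{eqn:system}). By (A1), every row of $V$
has at most one negative entry, and this entry is $-1$. So rounding all
coordinates of $y$ down increases each entry of $Vy$ by less than $1$. As
$\beta$ is integral, $\lfloor y\rfloor$ is again a solution. Therefore $z$ is
a sum of points $b_i$ and $a_{\pm v_j}$, and the number of summands is
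$\deg(z)$. This proves (1), and (2) follows from the bijection above.
\end{proof}

With this lemma, Theorem~\ref{thm:faces} is a translation of
Proposition~\ref{prop:chain}.

\begin{proof}[Proof of Theorem~\ref{thm:faces}]
The polytope $P$ satisfies the dimension bound by (\ref{eqn:dimension}). Let
$\prec$ be a term order on $S_P$ and let $w$ be a generic weight for it. For
$v\in\cV$ define
\[
c(v)=w(a_{-v})-w(a_v)+\sum_{i=1}^r v(i)\,w(b_i).
\]
Then $c(-v)=-c(v)$. If $v\neq v'$, then $w(a_v)$ has coefficient $-1$ or $-2$
in $c(v)-c(v')$. The entries of $w$ are linearly independent over $\QQ$, so
$c$ is injective.

Let $V$ and $M$ be given by Proposition~\ref{prop:chain}, and consider the
fiber of Lemma~\ref{lem:normalface} with $\mu=M$ and $\beta=(VM)^+$. It
contains the two monomials
\[
X^{(0)}=\prod_iX_{b_i}^{(VM)^+_i}\prod_jX_{a_{-v_j}}^{M_j}
\qquad\text{and}\qquad
X^{(M)}=\prod_iX_{b_i}^{(VM)^-_i}\prod_jX_{a_{v_j}}^{M_j},
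\]
which are coprime. By the definition of $c$, the weight of $X^{(y)}$ is the
weight of $X^{(0)}$ minus $G(y)$. So Proposition~\ref{prop:chain} says that
$X^{(M)}$ is the only monomial in this fiber that is lighter than $X^{(0)}$.
By Lemma~\ref{lem:secondbest}, $X^{(0)}$ is a minimal generator of
$\ini(I_P)$. It involves only variables of $F_V$, so it is also a minimal
generator of $\ini(I_{F_V})$. One of its exponents $M_j$ is $2^k$.
\end{proof}

The main theorem now follows by completion.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:completion} to the polytope $P$ of
Theorem~\ref{thm:faces}. This gives a normal lattice polytope of dimension at
most $6144(k+2)^2$ that contains $P$ and has every normal face of $P$ as a
face. A lattice pyramid of height one over a normal polytope is normal, so by
taking such pyramids we obtain a polytope $Q$ with the same properties and of
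dimension exactly $d$.

Any term order on $S_Q$ restricts to a term order on $S_P$. Let $F$ be the
normal face that Theorem~\ref{thm:faces} provides for this order. Then $F$ is
a face of $Q$, and the claim follows from Lemma~\ref{lem:face}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:questions}]
Let $k$ be maximal with $6144(k+2)^2\leq d$. Then $k\geq22$, and therefore
$d+1\leq6144(k+3)^2<2^k$. So for the polytope $Q$ of Theorem~\ref{thm:main},
every monomial initial ideal $J$ of $I_Q$ has a minimal generator of degree
greater than $d+1$.

As $Q$ is normal, the Hilbert series of $S_Q/J$ is the Ehrhart series
$h^*(t)/(1-t)^{d+1}$ of $Q$, and $h^*$ has degree at most $d$. If $S_Q/J$ were
Cohen--Macaulay, then its Castelnuovo--Mumford regularity would equal the
degree of $h^*$. \cite[Chapter~4]{Eisenbud} Then $J$ would be generated in
degree at most $d+1$, a contradiction.
\end{proof}

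\begin{proof}[Proof of Corollary~\ref{cor:cones}]
Let $u$ be the exponent vector of a minimal generator of the initial ideal
with $u_a\geq2^k$ for some $a$. Then $u-e_a$ is standard, so it lies in one of
the discrete cones. The unit vector $e_a$ is not a generator of this cone,
since otherwise $u$ would be standard. Hence the apex has $a$-th coordinate
$u_a-1\geq2^k-1$.
\end{proof}

Two related problems are not decided by our argument. We do not know whether
some function of the dimension alone bounds the degree of the best Gr\"obner
basis of a normal polytope. By Theorem~\ref{thm:main}, such a function has to
be at least $2^{\Omega(\sqrt d)}$. We also do not know whether every normal
toric ideal has an initial ideal without embedded primes. This property is
weaker than the one in (Q2) and is studied in \cite{HT}.

\end{document}
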